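\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\A}{\mathfrak{A}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Lam}{\mathcal{L}}
\newcommand{\Cthree}{\mathbf{C}^{3}}
\newcommand{\FPC}{\textup{FPC}}
\newcommand{\symd}{\mathbin{\triangle}}
\DeclareMathOperator{\supp}{supp}

\title{Every Graph Has Weisfeiler-Leman Dimension at Most Two\\ after Marking a Bounded Number of Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
No fixed dimension of the Weisfeiler-Leman algorithm identifies all graphs. Brachter and Schweitzer observed that the standard counterexamples become easy once sets of vertices can be pebbled, and they asked how powerful the resulting game is. We show that it solves graph isomorphism with a bounded number of pebbles.

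More precisely, there is an absolute constant $b$ such that every graph has $b$ sets of vertices with the following property: once these sets are marked, the $2$-dimensional Weisfeiler-Leman algorithm identifies the graph. The sets can be computed in polynomial time, and the dimension $2$ is best possible.

It follows that monadic second order logic with a fixed number of variables defines every finite graph up to isomorphism. Moreover, every polynomial-time property of unordered graphs is expressible in fixed-point logic with counting preceded by $b$ existential set quantifiers.
\end{abstract}

\section{Introduction}

The $k$-dimensional Weisfeiler-Leman algorithm ($k$-WL) is the basic combinatorial test for isomorphism. It \emph{identifies} a structure if it distinguishes it from all non-isomorphic structures, and the least such $k$ is the \emph{WL-dimension} of the structure. The dimension is bounded for almost all graphs~\cite{BES} and on every class that excludes a minor~\cite{Grohe}. In general it is not: Cai, F\"urer and Immerman~\cite{CFI} constructed graphs on $n$ vertices of dimension $\Omega(n)$. Their construction also shows that fixed-point logic with counting (\FPC) cannot express all polynomial-time properties of graphs.

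Brachter and Schweitzer~\cite{BS} extended the algorithm to finite groups. They encoded CFI-graphs into $p$-groups and found that the dimension of the resulting groups is at most $3$. The reason is that a single group element encodes an entire set of vertices, and one suitably chosen set exposes the twist in a CFI-graph. This led them to consider a pebble game in which pebbles can be placed on sets, or equivalently, monadic second order logic with a bounded number of variables. They left open what this game can express and how it relates to the games on groups.

One might expect that a more elaborate construction defeats the new game as well. A bounded number of sets provides only a bounded number of colors, whereas $\log_2 n$ sets are needed to give all vertices different names. A bounded number of colors cannot even destroy all automorphisms, as cliques show. Furthermore, graphs may contain obstructions at arbitrarily many nested scales, so one cannot afford a fresh set for each scale.

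\textbf{Contribution.} We prove that no such construction exists.

\begin{thm}\label{thm:main}
There is an absolute constant $b$ such that every finite graph $\Gamma$ has sets of vertices $X_1,\dots,X_b$ for which the $2$-dimensional Weisfeiler-Leman algorithm identifies $(\Gamma,X_1,\dots,X_b)$. Such sets can be computed in deterministic polynomial time.

The same holds for all finite structures with unary and binary relations, regardless of the number of relations.
\end{thm}

Equivalently, every graph has a vertex coloring with a bounded number of colors under which its WL-dimension is at most $2$. The dimension cannot be lowered to $1$ (Observation~\ref{obs:one}). Our proof gives $b=4046$, and we make no attempt to optimize this number. We are not aware of an earlier bound that is independent of the number of vertices, for any fixed dimension.

The theorem determines the power of the game of Brachter and Schweitzer. Together with its proof, it has the following consequences.

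\begin{thm}\label{thm:logic}
The following statements hold for the constant $b$ of Theorem~\ref{thm:main}.
\begin{enumerate}
\item On any two non-isomorphic graphs, Spoiler wins the set pebble game with $b$ set pebbles and three vertex pebbles.
\item Every finite graph is defined up to isomorphism by a sentence of monadic second order logic, without counting, that has three vertex variables and $b+2$ set variables.
\item Every polynomial-time decidable, isomorphism-closed class of graphs is defined by a sentence $\exists X_1\dots\exists X_b\,\varphi$, and also by a sentence $\forall X_1\dots\forall X_b\,\psi$, where $\varphi$ and $\psi$ are formulas of \FPC.
\end{enumerate}
\end{thm}

Part~3 is a counterpart of the Immerman-Vardi theorem~\cite{Imm,Vardi} in which a fixed number of sets replaces the linear order. The sets are not canonical, so we obtain neither a logic for polynomial time nor a polynomial-time isomorphism test. As for groups, we deduce that the collapse of the dimension observed in~\cite{BS} does not depend on special features of CFI-graphs (Corollary~\ref{cor:groups}).

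The proof separates the structure of the graph from the choice of the sets. We first fix a recursive decomposition of the graph that does not refer to the sets at all. Each step either cuts some classes of vertices into pieces or breaks the graph into independent parts. The only purpose of the sets is to tell the pieces apart. For this it suffices that certain pairs of sets of vertices contain different numbers of marked vertices. These requirements arise at many scales, but they live in a laminar family. This allows us to satisfy them from the small scales to the large ones, with each scale leaving just one vertex per set undecided.

\subsection{Further related work}

The closest predecessors of our decomposition are the algorithms of Goldberg~\cite{Gol} and of Corneil and Goldberg~\cite{CG}, which solve isomorphism and canonization in time $2^{\mathcal{O}(n)}$. They combine refinement with splitting a graph into homogeneously connected parts. Such splittings are also used to bound the WL-dimension in~\cite{GN,KN}. A running time of $2^{\mathcal{O}(n)}$ suggests that $\mathcal{O}(n)$ bits suffice to describe the necessary choices. The difficulty in our setting is that these bits must be attached to unordered vertices and be readable by a logic with three variables.

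Our use of distinguishing sets in coherent configurations goes back to Babai~\cite{Bab81}, and the first counting argument in Lemma~\ref{lem:cluster} is his. Lemma~\ref{lem:fisher} is the usual proof of Fisher's inequality. Colorings with few colors that destroy automorphisms have a long history in permutation group theory, see for example~\cite{Seress}. Destroying automorphisms is not enough for us, since rigid graphs can have large WL-dimension.

Blumensath and Courcelle~\cite{BC} study on which graph classes a monadic second order formula with set parameters defines a linear order. Refinement algorithms are also known to gain power from random vertex labels with unbounded range~\cite{ACGL} and from random perturbations of the edges~\cite{AKM}. Curticapean, Neuen, Nikabadi, Seppelt and Young~\cite{CNNSY} recently introduced a dense variant of the WL-algorithm that is tied to cliquewidth. In contrast to the set pebble game, no fixed dimension of their algorithm distinguishes all non-isomorphic graphs~\cite[Corollary~8.2]{CNNSY}.

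\section{Preliminaries and notation}

\paragraph{Structures.} A \emph{binary structure} $\A$ is a finite nonempty set $V$ of \emph{vertices} together with finitely many unary and binary relations. Graphs are a special case. A \emph{marking} is a map $\chi\colon V\to\{0,1\}^b$. We identify it with the $b$ sets on which its coordinates equal $1$, and we write $(\A,\chi)$ for the expansion of $\A$ by these sets.

For binary relations $R,S$ we write $R(u):=\{v\mid (u,v)\in R\}$, we denote the transpose by $R^{-1}$, and we set $R\circ S:=\{(u,w)\mid (u,v)\in R\text{ and }(v,w)\in S\text{ for some }v\}$. A family of sets is \emph{laminar} if any two of its members are disjoint or comparable under inclusion.

\subsection{The WL-algorithm and counting logic}

The algorithm $2$-WL initially colors every pair of vertices by its atomic type. It then repeatedly appends to the color of $(u,v)$ the multiset that contains, for every vertex $w$, the pair of colors of $(u,w)$ and $(w,v)$. The resulting \emph{stable coloring} is computable in polynomial time. Let $\Cthree$ be first order logic with counting quantifiers and three variables. We use the following standard facts~\cite{CFI,Hella,IL,Otto}.
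\begin{itemize}
\item Two pairs have the same stable color if and only if they satisfy the same $\Cthree$-formulas. In particular, every color class is definable in $\Cthree$.
\item A structure is identified by $2$-WL if and only if a $\Cthree$-sentence defines it up to isomorphism. In this case Spoiler wins the bijective $3$-pebble game against every non-isomorphic structure.
\item Given a numbering of the initial colors, \FPC\ defines the stable coloring together with a numbering of its colors.
\end{itemize}

\subsection{Coherent configurations}

A \emph{coherent configuration} $\X$ on $V$ is a partition of $V\times V$ into \emph{basis relations} with three properties. The diagonal is a union of basis relations. The transpose of a basis relation is a basis relation. For all basis relations $R,S$, the number of $w$ with $(u,w)\in R$ and $(w,v)\in S$ depends only on the basis relation containing $(u,v)$, which we denote by $c(u,v)$.

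The color classes of the stable coloring of $\A$ form a coherent configuration, the \emph{coherent closure} of $\A$. Conversely, we regard a configuration as a binary structure with one symbol for each basis relation.

The basis relations on the diagonal partition $V$ into \emph{fibers}. By a \emph{relation of $\X$} we mean a union of basis relations. These are closed under Boolean operations, transposition and composition. Every basis relation is contained in $X\times Y$ for some fibers $X,Y$. If $R\subseteq X\times Y$ is a relation of $\X$, then $|R(u)|$ is the same for all $u\in X$ and is called the \emph{valency} of $R$. Likewise $|R^{-1}(y)|$ is the same for all $y\in Y$. If an equivalence relation on $V$ is a relation of $\X$, then the restriction of $\X$ to any of its classes is coherent.

For fibers $X,Y$, possibly equal, and $u,v\in X$ define
\[
 D_Y(u,v):=|\{y\in Y\mid c(u,y)\neq c(v,y)\}|.
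\]
This function satisfies the triangle inequality, and its value depends only on $c(u,v)$.

\subsection{The set pebble game}

The game is described informally in~\cite{BS}, and we use the following version. It extends the bijective pebble game on two graphs by pairs of \emph{set pebbles}. In a set move, Spoiler places a set pebble on a set of vertices of one graph, and Duplicator places its partner on a set of vertices of the other graph. Spoiler wins if the pebbled vertices do not define a partial isomorphism that respects membership in the pebbled sets.

Requiring Duplicator to preserve inclusions, or to announce a bijection between the power sets, only helps Spoiler. Part~2 of Theorem~\ref{thm:logic} covers the version in which vertex moves are not bijective either.

\section{The structure of large fibers}\label{sec:fibers}

Throughout this section $\X$ is a coherent configuration. We call a fiber \emph{large} if it has at least $2^{2048}$ vertices. All numerical inequalities about large fibers below hold with room to spare.

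\begin{lem}\label{lem:average}
Let $X$ and $Y$ be fibers.
\begin{enumerate}
\item If $D_Y(u,v)\leq\delta$ for all $u,v\in X$, then there is a basis relation $R\subseteq X\times Y$ whose complement in $X\times Y$ has valency at most $\delta$.
\item For all $u,v\in X$ there is a relation $S\subseteq X\times Y$ of $\X$ with $|S(u)\symd S(v)|\geq D_Y(u,v)/2$. It can be found in polynomial time.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p_1\geq p_2\geq\dots$ be the densities of the basis relations in $X\times Y$. For a fixed $y\in Y$ and independent uniform $u,v\in X$, we have $c(u,y)=c(v,y)$ with probability $\sum_i p_i^2\leq p_1$. Hence $\delta\geq(1-p_1)|Y|$, which proves Part~1.

For Part~2, include each basis relation in $S$ independently with probability $1/2$. Every $y$ counted by $D_Y(u,v)$ then lies in $S(u)\symd S(v)$ with probability $1/2$. The method of conditional expectations finds a suitable $S$.
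\end{proof}

\begin{dfn}
A large fiber $X$ is \emph{clique-like} if it can be partitioned into \emph{blocks} of size at most $|X|^{1/4}$ such that the pairs of vertices from different blocks form a single basis relation. We write $E_X$ for the relation of lying in the same block.

The \emph{clusters} of a large fiber $X$ are the connected components of the graph on $X$ that joins distinct $u,v$ whenever $D_X(u,v)\leq|X|^{1/10}$.
\end{dfn}

In a clique-like fiber $X$, the complement of $E_X$ is a basis relation of valency greater than $|X|/2$. The blocks are therefore uniquely determined, and we have the following principle.
\begin{equation}\label{eq:small}
\text{Every relation $R\subseteq X\times X$ of $\X$ of valency at most $|X|/2$ is contained in $E_X$.}
\end{equation}

\begin{lem}\label{lem:cluster}
A large fiber with only one cluster is clique-like.
\end{lem}

\begin{proof}
Let $X$ be the fiber, $m:=|X|$ and $\theta:=m^{1/10}$. The graph that defines the clusters is a relation of $\X$, so it is regular of some degree $d$. It is connected by assumption, and the distance from $u$ to $y$ in it is determined by $c(u,y)$.

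Fix $y\in X$. Every $u\neq y$ has a neighbor $v$ that is closer to $y$. This gives $m-1$ different edges $uv$ with $c(u,y)\neq c(v,y)$. Each of the $md/2$ edges arises in this way for at most $\theta$ vertices $y$. Thus $m(m-1)\leq\theta md/2$, and so $d\geq m/\theta$.

Taking every third vertex of a shortest path yields pairwise disjoint neighborhoods. The diameter of the graph is therefore at most $3\theta$, and $D_X(u,v)\leq3\theta^2$ for all $u,v\in X$. By Lemma~\ref{lem:average} there is a basis relation $R\subseteq X\times X$ whose complement $E$ has valency $e\leq 3m^{1/5}\leq m^{1/4}$.

Since $R$ contains more than half of all pairs, $E$ is reflexive and symmetric. The relation $E\circ E$ has valency at most $e^2<m-e$. It cannot contain $R$ and is hence disjoint from $R$. So $E$ is transitive, and its classes are the required blocks.
\end{proof}

We next consider the connections between fibers. Two distinct fibers $X,Y$ are \emph{linked} if $X\times Y$ is not a basis relation. A fiber of size $1$ is not linked to any fiber.

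\begin{lem}\label{lem:fisher}
If a clique-like fiber $X$ is linked to a fiber $Y$, then $|Y|\geq|X|^{3/4}$.
\end{lem}

\begin{proof}
Let $R\subsetneq X\times Y$ be a basis relation and let $r$ be its valency. The number $\lambda:=|R(u)\cap R(v)|$ is the same for all $u,v$ from different blocks. If $\lambda=r$, then all sets $R(u)$ coincide, which forces $R=X\times Y$. So $\lambda<r$.

Choose one vertex $u$ from each block. The characteristic vectors of the sets $R(u)$ have the positive definite Gram matrix $(r-\lambda)I+\lambda J$, where $J$ is the all-ones matrix. They are thus linearly independent, and $|Y|$ is at least the number of blocks.
\end{proof}

\begin{dfn}
Two linked clique-like fibers $X,Y$ are \emph{aligned} if there is a bijection between their blocks such that all pairs in $X\times Y$ from non-corresponding blocks lie in one basis relation. Otherwise they are \emph{in conflict}.
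\end{dfn}

Both notions are symmetric in $X$ and $Y$.

\begin{lem}\label{lem:conflict}
If $X$ and $Y$ are in conflict, then $D_Y(u,v)>|Y|^{1/10}$ for all $u,v$ from different blocks of $X$.
\end{lem}

\begin{proof}
Set $\delta:=|Y|^{1/10}$. Suppose that $D_Y(u,v)\leq\delta$ for one pair from different blocks. Then this holds for all such pairs, and the triangle inequality gives $D_Y(u,v)\leq2\delta$ for all $u,v\in X$. By Lemma~\ref{lem:average}, the complement $F$ of some basis relation in $X\times Y$ has valency at most $2\delta$. Consequently $F^{-1}$ has valency at most $2\delta|X|/|Y|$. The product of the two valencies is at most $4|X||Y|^{-4/5}$.

It follows that $F\circ E_Y\circ F^{-1}$ has valency at most
\[
 4|X||Y|^{-4/5}|Y|^{1/4}\leq|X|/2.
\]
Lemma~\ref{lem:fisher} gives $|X|\leq|Y|^{4/3}$, so $F^{-1}\circ E_X\circ F$ has valency at most
\[
 4|X|^{5/4}|Y|^{-4/5}\leq4|Y|^{13/15}\leq|Y|/2.
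\]
By~\eqref{eq:small}, all $F$-neighbors of a block of $Y$ lie in one block of $X$, and vice versa. Since the fibers are linked, $F$ is nonempty, and so every vertex of $X\cup Y$ has an $F$-neighbor. Thus $F$ induces a bijection between the blocks. This shows that $X$ and $Y$ are aligned, a contradiction.
\end{proof}

A basis relation in $X\times Y$ is \emph{dominant} if it contains more than half of the pairs in $X\times Y$.

\begin{lem}\label{lem:sum}
Suppose that $\X$ has at least two vertices, that every fiber is a singleton or clique-like, and that no two fibers are in conflict. Then every product of two fibers contains a dominant basis relation. The union $F$ of all non-dominant basis relations is symmetric and has at least two connected components, and no component contains a large fiber.
\end{lem}

\begin{proof}
The existence of the dominant relations is immediate from the definitions, and the transpose of a dominant relation is dominant. Vertices that form singleton fibers are isolated in $F$. It therefore suffices to show that different blocks of a clique-like fiber $X$ lie in different components.

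An $F$-edge inside a fiber stays within a block. An $F$-edge between two fibers $Y,Z$ joins corresponding blocks of aligned fibers. The relation of lying in corresponding blocks equals $E_Y\circ(F\cap(Y\times Z))\circ E_Z$, so it is a relation of $\X$.

Consider an $F$-walk from $u\in X$ to $v\in X$. Composing the block bijections along the walk gives a permutation $\sigma$ of the blocks of $X$ that maps the block of $u$ to the block of $v$. The pairs $(x,x')$ such that $\sigma$ maps the block of $x$ to the block of $x'$ form a relation of $\X$. Its valency is the block size of $X$. By~\eqref{eq:small}, $u$ and $v$ lie in the same block.
\end{proof}

\section{Decomposing a structure}\label{sec:tree}

We now associate a rooted tree with a binary structure $\A$ on a set $V$ of $n$ vertices. Its nodes are coherent configurations on subsets of $V$. No marking is involved in its definition.

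\begin{dfn}\label{dfn:tree}
The root of the \emph{decomposition tree} of $\A$ is the coherent closure of $\A$. A node with one vertex is a leaf. At every other node $\X$ we use the first of the following rules that applies.
\begin{description}
\item[Rule 1.] If some fiber is neither a singleton nor large, cut every such fiber into single vertices.
\item[Rule 2.] If some large fiber is not clique-like, cut every such fiber into its clusters.
\item[Rule 3.] If some fibers are in conflict, form the \emph{conflict graph}, whose vertices are the fibers and whose edges are the conflicts. Cut every fiber of maximum degree in this graph into its blocks.
\item[Rule 4.] Otherwise Lemma~\ref{lem:sum} applies. The children of $\X$ are its restrictions to the components of $F$.
\end{description}
In Rules 1--3 we call the resulting subsets \emph{pieces}. The node then has one child, namely the coherent closure of $\X$ expanded by one unary relation for each piece.
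\end{dfn}

Every fiber that is cut has at least two pieces. For Rule~2 this is Lemma~\ref{lem:cluster}. Hence the number of vertices minus the number of fibers drops from every node to each of its children. The only exception is a node all of whose fibers are singletons, and its children are leaves. So the tree has depth at most $n$ and can be computed in polynomial time. Every fiber of a child is contained in a fiber of its parent, and siblings have disjoint vertex sets. Thus the fibers of all nodes form a laminar family.

\begin{dfn}
A marking $\chi$ of $\A$ is \emph{adequate} if the following holds at every node $\X$ at which one of Rules 1--3 is used: any two vertices in different pieces of the same fiber are distinguished by a $\Cthree$-formula in $(\X,\chi)$. Here $\chi$ is restricted to the vertices of $\X$.
\end{dfn}

We reduce adequacy to conditions that only involve counting.

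\begin{dfn}
A \emph{test} is a pair $(A,B)$ of subsets of $V$. A marking $\chi$ \emph{passes} the test if $\sum_{v\in A}\chi(v)\neq\sum_{v\in B}\chi(v)$, where the sums are integer vectors.

A \emph{test system} consists of a laminar family $\Lam$ of subsets of $V$ of size at least $2^{2048}$, called \emph{hosts}, and of at most $|Y|^3$ tests for each host $Y$. Every test $(A,B)$ of $Y$ must satisfy $A,B\subseteq Y$ and $|A\symd B|\geq|Y|^{1/11}$.
\end{dfn}

\begin{lem}\label{lem:tests}
From $\A$ one can compute in polynomial time a test system such that every marking that passes all its tests satisfies the condition of adequacy at all nodes that use Rule~2 or Rule~3.
\end{lem}

\begin{proof}
For every fiber $X$ that is cut by one of these rules we choose a host $Y$, which is a fiber of the same node. For Rule~2 we take $Y:=X$.

For Rule~3 let $d\geq1$ be the maximum degree of the conflict graph. Any $j$ fibers of degree $d$ have at least $j$ neighbors in total. By Hall's theorem we can assign to every fiber $X$ of degree $d$ a neighbor $Y$ such that different fibers receive different neighbors. We take this neighbor as the host.

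In both cases, vertices $u,v$ in different pieces of $X$ satisfy $D_Y(u,v)>|Y|^{1/10}$. This follows from the definition of clusters and from Lemma~\ref{lem:conflict}, respectively. Lemma~\ref{lem:average} provides a relation $S\subseteq X\times Y$ of the node with
\[
 |S(u)\symd S(v)|\geq|Y|^{1/10}/2\geq|Y|^{1/11}.
\]
We add $(S(u),S(v))$ to the tests of $Y$. If a marking passes this test, then one of the marked sets meets $S(u)$ and $S(v)$ in different numbers of vertices. A formula with one counting quantifier then distinguishes $u$ from $v$.

The hosts are large fibers and thus form a laminar family. It remains to count the tests of a host $Y$, which may be a fiber of several consecutive nodes. If $Y$ is a host for Rule~2, then it is cut immediately. This happens at most once and contributes at most $|Y|^2$ tests.

Suppose that $Y$ is the host of $X$ for Rule~3. Then $|X|\leq|Y|^{4/3}$ by Lemma~\ref{lem:fisher}, so at most $|Y|^{8/3}$ tests are added. We claim that $Y$ is not clique-like at any later node of which it is still a fiber. We argue by induction along the tree, so we may assume that only Rules~1 and~2 have been used since. In particular, the later node has the same vertices and refines the earlier one.

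Fix $x\in X$. The fiber of $x$ in the later node is contained in a block of $X$. Its size is thus at most $|X|^{1/4}\leq|Y|^{1/3}$. It is linked to $Y$, because $c(x,y)$ already took different values for $y\in Y$ in the earlier node. By Lemma~\ref{lem:fisher}, $Y$ is not clique-like. This proves the claim.

So $Y$ is a host for Rule~3 at most once, and it has at most $|Y|^2+|Y|^{8/3}\leq|Y|^3$ tests altogether.
\end{proof}

\section{Passing all tests with a bounded number of sets}\label{sec:marking}

A random marking is likely to pass all tests of one host. However, a vertex can lie in many nested hosts, and a large host can contain a huge number of small ones. A union bound over all hosts is therefore not available.

\begin{thm}\label{thm:hash}
For every test system there is a marking $V\to\{0,1\}^{1998}$ that passes all tests. It can be computed in polynomial time.
\end{thm}

Say that a host $Y$ has \emph{level} $j$ if $2^{2^j}\leq|Y|<2^{2^{j+1}}$. All levels are at least $11$. For $a\in\{0,\dots,5\}$ let $\Lam_a$ consist of the hosts whose level is congruent to $a$ modulo $6$. We use $333$ separate coordinates for each of these six families. The following lemma is stated in a form that allows an induction: one prescribed vertex is left undecided.

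\begin{lem}\label{lem:free}
Let $Y\in\Lam_a$ and $y\in Y$. There is a map $Y\setminus\{y\}\to\{0,1\}^{333}$ such that each of its extensions to $Y$ passes the tests of all hosts in $\Lam_a$ that are contained in $Y$.
\end{lem}

\begin{proof}
We use induction on the level $j$ of $Y$. Set $s:=2^{2^j}\geq2^{2048}$. Call a test \emph{current} if it belongs to a host of level $j$ that is contained in $Y$. By laminarity there are fewer than $|Y|<s^2$ such hosts, so there are fewer than $s^8$ current tests. Each of them satisfies $|A\symd B|\geq s^{1/11}$.

All other hosts of $\Lam_a$ inside $Y$ have level at most $j-6$, and hence size less than $s^{1/32}$. The maximal ones among them are pairwise disjoint. Together with the singletons of the vertices that they do not cover, they partition $Y$ into \emph{parts} of size less than $s^{1/32}$.

\emph{Reserving vertices.} From every part that does not contain $y$ choose one vertex, uniformly and independently. Let $T$ be the set of chosen vertices. For a current test $(A,B)$, the number $|T\cap(A\symd B)|$ is a sum of independent indicator variables. Its expectation is at least
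\[
 \frac{s^{1/11}-s^{1/32}}{s^{1/32}}=s^{21/352}-1\geq2s^{1/18}.
\]
By the Chernoff bound, it is less than $s^{1/18}$ with probability at most $\exp(-s^{1/18}/4)<s^{-9}$. We can thus fix $T$ such that
\begin{equation}\label{eq:hits}
 |T\cap(A\symd B)|\geq s^{1/18}\qquad\text{for all current tests }(A,B).
\end{equation}

\emph{Lower levels.} Every part contains exactly one vertex of $T\cup\{y\}$. Apply the induction hypothesis to each part that is a host, with this vertex left undecided. This defines the map on $Y\setminus(T\cup\{y\})$. All tests of lower level inside $Y$ are now passed, whatever values we assign on $T\cup\{y\}$.

\emph{The current level.} Assign independent uniform values in $\{0,1\}^{333}$ to the vertices of $T$. Consider a current test $(A,B)$ and one coordinate, and fix the value of this coordinate at $y$. The difference between the sums over $A$ and over $B$ is then a constant plus a binomial random variable with $h:=|T\cap(A\symd B)|$ fair trials. By~\eqref{eq:hits}, it vanishes with probability at most
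\[
 2^{-h}\binom{h}{\lfloor h/2\rfloor}\leq h^{-1/2}\leq s^{-1/36}.
\]
Call the coordinate \emph{bad} for the test if the difference vanishes for at least one of the two values at $y$. This has probability at most $2s^{-1/36}\leq s^{-1/37}$. The coordinates are independent, so all $333$ of them are bad with probability at most $s^{-9}$.

Since there are fewer than $s^8$ current tests, some assignment on $T$ gives every current test a coordinate that is not bad. With this assignment, all current tests are passed for every value at $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hash}]
For each $a$, apply Lemma~\ref{lem:free} to the maximal hosts of $\Lam_a$, which are pairwise disjoint. Choose the remaining values arbitrarily and concatenate the six maps.

The recursion treats each host at most once. In both random experiments the expected number of failing tests is less than $1$. Conditional on any partial outcome, the failure probability of a test can be computed exactly in polynomial time. Indeed, it is obtained from the distributions of sums of independent indicator variables. The method of conditional expectations therefore makes the construction deterministic.
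\end{proof}

\begin{cor}\label{cor:adequate}
Every binary structure has an adequate marking $V\to\{0,1\}^{4046}$, and such a marking can be computed in polynomial time.
\end{cor}

\begin{proof}
Lemma~\ref{lem:tests} and Theorem~\ref{thm:hash} take care of Rules~2 and~3 with $1998$ coordinates. The fibers cut by Rule~1 are pairwise disjoint throughout the tree, because their vertices form singleton fibers afterwards. Each of them has fewer than $2^{2048}$ vertices. With $2048$ further coordinates we can make the marking injective on each of these fibers.
\end{proof}

\section{The Weisfeiler-Leman dimension of the marked structure is at most 2}

From now on let $b:=4046$. Recall that a formula with at most two free variables can be substituted for a relation symbol in a $\Cthree$-formula without increasing the number of variables.

\begin{lem}\label{lem:identify}
Let $\chi$ be an adequate marking of $\A$. For every node $\X$ of the decomposition tree, the structure $(\X,\chi)$ is defined up to isomorphism by a $\Cthree$-sentence.
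\end{lem}

\begin{proof}
We proceed from the leaves to the root. For leaves the statement is clear.

Suppose that $\X$ uses one of Rules 1--3, and let $\X'$ be its child. Vertices in different fibers are distinguished by their loops. Together with adequacy, this shows that every piece is definable in $(\X,\chi)$ by a $\Cthree$-formula. Hence so is every basis relation of $\X'$. Substitute these definitions into the sentence for $(\X',\chi)$. Add a conjunct saying that each basis relation of $\X$ is the appropriate union of the defined relations.

In any model of the resulting sentence, the defined relations and the marked sets form a copy of $(\X',\chi)$. The additional conjunct shows that the model itself is a copy of $(\X,\chi)$.

Now suppose that $\X$ uses Rule~4 and has $m$ vertices. Let $x\sim y$ say that $x$ and $y$ are joined by a walk of length at most $m$ in the symmetric closure of $F$. This can be written with three variables. It defines an equivalence relation in every structure with $m$ vertices.

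For each $\Cthree$-sentence $\psi$ there is a $\Cthree$-formula $\psi^*(x)$ saying that the substructure induced on the $\sim$-class of $x$ satisfies $\psi$. To obtain it, translate $\psi$ recursively, keeping track of a nonempty set of variables that are known to lie in the class. This set includes all free variables of the current subformula. A quantifier over $y$ is guarded by $y\sim z$, where $z\neq y$ is a variable from the set. If $y$ is the only variable in the set, first copy its value by means of $\exists z\,(z=y\wedge\cdots)$.

By induction, each isomorphism type $\tau$ of substructures of $(\X,\chi)$ induced on a component is defined by a sentence $\psi_\tau$. We describe $(\X,\chi)$ by the following statements.
\begin{enumerate}
\item There are exactly $m$ vertices.
\item For each type $\tau$, the number of vertices satisfying $\psi^*_\tau$ is the same as in $(\X,\chi)$.
\item If $x\not\sim y$, then exactly one binary relation holds for $(x,y)$, namely the dominant relation of the fibers of $x$ and $y$.
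\end{enumerate}
By the first two statements, the $\sim$-classes of any model can be matched with the components so that matched substructures are isomorphic. These isomorphisms preserve the fibers, which are determined by the loops. By the third statement they combine to an isomorphism of the whole structures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute an adequate marking $\chi$ by Corollary~\ref{cor:adequate}, and apply Lemma~\ref{lem:identify} to the root $\X$. The basis relations of $\X$ are $\Cthree$-definable in $\A$. Conversely, every relation of $\A$ is a union of basis relations or of fibers. Substituting as in the proof of the lemma gives a $\Cthree$-sentence that defines $(\A,\chi)$ up to isomorphism.
\end{proof}

\begin{obs}\label{obs:one}
For every $K$ there is a graph that is not identified by $1$-WL under any coloring with $K$ colors.
\end{obs}

\begin{proof}
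Take $K^3+1$ disjoint triangles. In every coloring two of them are colored alike. Replace these two by a hexagon that runs through their color sequence twice. The new colored graph is not isomorphic to the old one, and $1$-WL does not distinguish them.
\end{proof}

\section{Consequences for logics and groups}

\subsection{Logics with set variables}

For the third part of Theorem~\ref{thm:logic} we need a uniform version of Lemma~\ref{lem:identify}. It is here that we use that the rules of Definition~\ref{dfn:tree} involve no choices. Recall that \FPC\ has a second, ordered sort of numbers.

\begin{lem}\label{lem:fpc}
There is an \FPC-sentence that holds in a marked graph $(\Gamma,\chi)$ if and only if $\chi$ is adequate. There is an \FPC-formula that defines an isomorphic copy of $\Gamma$ on the numbers $1,\dots,n$ whenever $\chi$ is adequate.
\end{lem}

\begin{proof}
We refer to the node of depth $i$ that contains a vertex $v$ by the pair $(i,v)$. By induction on $i\leq n$ we define the vertex set of each node and a numbering of its basis relations. For the root we take the numbered stable coloring of $\Gamma$.

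Given a numbered node $\X$, the applicable rule and the resulting partition into pieces or components are definable by counting, arithmetic and transitive closure. For Rule~4 the children inherit the numbering. For Rules 1--3 compute the numbered stable coloring of $(\X,\chi)$. The condition of adequacy holds at this node if and only if no vertex color occurs in two pieces. If it fails, we report that $\chi$ is not adequate. Otherwise we number each piece by the least color occurring in it. The numbered stable coloring of $\X$ expanded by the numbered pieces is then the child.

A second induction, from the leaves to the root, defines for every node with $m$ vertices a copy of the numbered configuration on $\{1,\dots,m\}$. This is trivial for leaves. For Rules 1--3 take the copy of the child, and replace the number of each basis relation by the number of the basis relation of $\X$ containing it.

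For Rule~4 the copies of the children are relations on numbers, so they can be compared lexicographically. The multiplicity of a copy is the number of vertices in children having this copy, divided by its size. Place the copies, with their multiplicities and in increasing order, on consecutive intervals of $\{1,\dots,m\}$. Give every pair from different intervals the number of the dominant relation of its two fibers. This is a copy of $\X$.

Finally, the edge relation of $\Gamma$ is a union of basis relations of the root, so the copy of the root yields a copy of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:logic}]
For Part~1, Spoiler places the set pebbles on the sets provided by Theorem~\ref{thm:main} for the first graph. Whatever Duplicator answers, the two marked graphs are not isomorphic. Spoiler then wins the bijective $3$-pebble game on them.

For Part~2, let $\varphi$ be a $\Cthree$-sentence defining $(\Gamma,X_1,\dots,X_b)$. Then $\exists X_1\dots\exists X_b\,\varphi$ defines $\Gamma$. It remains to remove the counting quantifiers. The statement $|Y|\geq t$ can be expressed with two set variables that are used alternately, because $|Y|\geq t+1$ holds if and only if some $Y'\subsetneq Y$ satisfies $|Y'|\geq t$. Now replace every subformula $\exists^{\geq t}x\,\psi$ by
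\[
 \exists Y\,\big(|Y|\geq t\wedge\forall x\,(x\in Y\to\psi)\big).
\]
Neither $Y$ nor $Y'$ occurs freely in $\psi$, so the same two variables serve for all replacements.

For Part~3, let $\alpha$ be the sentence of Lemma~\ref{lem:fpc} that expresses adequacy. By the Immerman-Vardi theorem, every polynomial-time property of the ordered copy is expressible in fixed-point logic~\cite{Imm,Vardi}. So there is an \FPC-sentence $\beta$ that holds, for adequate markings, exactly if the graph belongs to the given class. Every graph has an adequate marking, so we can take $\varphi:=\alpha\wedge\beta$ and $\psi:=\neg\alpha\vee\beta$.
\end{proof}

\subsection{Groups constructed from graphs}

Let $p$ be an odd prime. For a graph $\Gamma$ let $G_\Gamma$ be the largest group of exponent $p$ and nilpotency class at most $2$ that is generated by the vertices of $\Gamma$ and in which adjacent vertices commute. This is Mekler's construction, as used in~\cite{BS}.

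The vertices form a basis of $G_\Gamma/G_\Gamma'$, and the commutators of the non-adjacent pairs form a basis of $G'_\Gamma$~\cite[Section~4]{BS}. Write $x_v\in\mathbb{F}_p$ for the coordinates of $x\in G_\Gamma$ modulo $G_\Gamma'$, and let $\supp(x):=\{v\mid x_v\neq0\}$. Then
\begin{equation}\label{eq:commute}
 [x,y]=1\iff x_vy_w=x_wy_v\text{ for all distinct non-adjacent vertices }v,w.
\end{equation}

Brachter and Schweitzer show that the generators are canonical, in a suitable sense, if there are no distinct vertices $v,w$ with $N(v)\subseteq N[w]$. Under this condition we can remove all further assumptions on the graph, at the price of a larger constant than their dimension $3$.

\begin{cor}\label{cor:groups}
There is an absolute constant $k$ such that $G_\Gamma$ has WL-dimension at most $k$ for every odd prime $p$ and every graph $\Gamma$ without distinct vertices $v,w$ satisfying $N(v)\subseteq N[w]$.
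\end{cor}

\begin{proof}
By~\cite[Section~3]{BS} it suffices to define $G:=G_\Gamma$ up to isomorphism in first order logic with counting, with a bounded number of variables. We may assume that $\Gamma$ has $n\geq2$ vertices. No vertex is adjacent to all others, so~\eqref{eq:commute} gives $Z:=Z(G)=G'$.

Call a non-central element $x$ \emph{basic} if there is no $y\notin\langle x\rangle Z$ with $C_G(x)\subseteq\langle x\rangle C_G(y)$. We claim that $x$ is basic if and only if $|\supp(x)|=1$.

Suppose first that $|\supp(x)|\geq2$, and let $v\in\supp(x)$. Every element of $C_G(x)$ can be multiplied by a power of $x$ to obtain some $z\in C_G(x)$ with $z_v=0$. By~\eqref{eq:commute} we have $z_w=0$ for all $w\notin N[v]$, so $z$ commutes with $v$. Thus $y:=v$ shows that $x$ is not basic.

Now suppose that $\supp(x)=\{v\}$ and $y\notin\langle x\rangle Z$. Choose $w\in\supp(y)\setminus\{v\}$ and $u\in N(v)\setminus N[w]$. Then $u\in C_G(x)$. However, no element of $\langle x\rangle u$ commutes with $y$, as~\eqref{eq:commute} fails for the pair $u,w$. This proves the claim.

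Consequently the vertices of $\Gamma$ correspond to the subgroups $\langle x\rangle Z$ with $x$ basic, and adjacency corresponds to commutation. Let $\ell(g)$ be the least number of basic elements whose product lies in $gZ$. Then $\ell(g)=|\supp(g)|$. The vertex of a basic element $x$ belongs to $\supp(g)$ if and only if $\ell(gx^a)<\ell(g)$ for some $a$.

All these notions are definable with a bounded number of variables, independent of $p$ and $n$, since powers and products can be built one factor at a time. Every set of vertices is the support of an element. We can therefore translate the sentence for $\Gamma$ from Part~2 of Theorem~\ref{thm:logic}, replacing its set variables by variables for group elements.

To this translation add the following statements. The group has order $|G|$, exponent $p$ and class $2$. Its center equals its commutator subgroup and has index $p^n$. There are exactly $n(p-1)|Z|$ basic elements, and they generate the group modulo its center. These statements also need only a bounded number of variables.

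Let $H$ be a model. Its basic elements make up $n$ one-dimensional subspaces that span $H/Z(H)$, so representatives of these subspaces form a basis. The translation thus has its intended meaning in $H$, and the commutation graph of the representatives is isomorphic to $\Gamma$. Since $Z(H)=H'$, the representatives generate $H$. Hence $H$ is a quotient of $G_\Gamma$ of the same order, and $H\cong G_\Gamma$.
\end{proof}

Pebbling sets of group elements is also enough to identify every finite group, for a much simpler reason.

\begin{obs}
Every finite group, expanded by three suitable subsets, is defined up to isomorphism by a first order sentence with three variables over the multiplication relation.
\end{obs}

\begin{proof}
Assume the group is nontrivial, and choose generators $g_1,\dots,g_d$ with $g_i\notin\langle g_1,\dots,g_{i-1}\rangle$. Mark the sets $\{g_1\}$, $X:=\{g_1,\dots,g_d\}$ and $Y:=\{g_ig_{i+1}\mid i<d\}$. For $j>1$, the only element of $Y$ in $\langle g_1,\dots,g_j\rangle\setminus\langle g_1,\dots,g_{j-1}\rangle$ is $g_{j-1}g_j$. So $g_{i+1}$ is the unique $x\in X\setminus\{g_1,\dots,g_i\}$ with $g_ix\in Y$. It follows that all generators, and then all elements, are definable with three variables. The sentence states that these definitions name each element exactly once, and it lists the multiplication table and the marked sets.
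\end{proof}

\section{Conclusion}

We showed that a bounded number of marked sets reduces the Weisfeiler-Leman dimension of every graph to at most $2$. The set pebble game with a bounded number of pebbles therefore distinguishes all non-isomorphic graphs. In particular, no analogue of the CFI-construction exists for this game or for monadic second order logic with boundedly many variables. Our results do not bound the WL-dimension of arbitrary unmarked groups, whose elements need not encode all subsets of any given set.

The least possible number of sets remains open. We do not know whether a single set suffices, either for dimension $2$ or for some larger constant dimension. Our proof spends many coordinates on the union bound and on fibers of bounded size, and an optimal result would need a finer analysis of both.

It is also open whether Theorem~\ref{thm:main} extends to relations of higher arity, with the number of sets and the dimension depending only on the arity. Theorem~\ref{thm:hash} does not depend on the arity, but the analysis of large fibers in Section~\ref{sec:fibers} is specific to binary relations.

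\end{document}
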